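\documentclass[a4paper,11pt]{amsproc}
\usepackage{amsmath,amssymb,amsthm,lmodern}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\w}{\mathsf W}
\newcommand{\q}{\mathsf Q}
\DeclareMathOperator{\rk}{rank}

\title[The Ramsey bound for partial $m$-ovoids]{The sharpness of the Ramsey bound for partial $m$-ovoids and related structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bamberg, Bishnoi, Ihringer and Ravi used Ramsey numbers to show that a partial $m$-ovoid in a binary polar space of rank $r$ has $O(r^m)$ points. We prove that the exponent $m$ is correct for $m=2$ and too large for every $m\ge3$.

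For $m\geq 3$ we lower the exponent to at most $(3m+2)/4$, by a rank argument that applies to all finite classical polar spaces. For $m=2$ we construct explicit triangle-free graphs on $t^{2-o(1)}$ vertices for which $A+I$ has rank at most $t$ over every field. These graphs determine the exponent for partial $2$-ovoids in binary polar spaces, for $2$-nearly orthogonal sets in positive characteristic, and for the rank-Ramsey problem for triangles. They also give a constructive proof that $R(3,t)\ge t^{2-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Many extremal problems in finite geometry ask how large a set of points can be if it has few points in each subspace of a given kind. In a finite classical polar space the natural subspaces to consider are the maximal ones, called generators. A set with at most $m$ points in each generator is a \emph{partial $m$-ovoid}, and for $m=1$ it is a \emph{partial ovoid}. Over the binary field these sets are closely related to Oddtown families, to nearly orthogonal sets of vectors, and to Ramsey graphs whose independence number is certified by the rank of a matrix.

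Bamberg, Bishnoi, Ihringer and Ravi \cite{BBIR} proved that a partial $m$-ovoid has fewer than $R(m+1,k+1)$ points, where $k$ is the largest size of a partial ovoid and $R$ denotes the Ramsey number. In a polar space of rank $r$ over $\F_2$ we have $k=O(r)$, so by \cite{AKS} their bound is $O(r^m/(\log r)^{m-1})$ for fixed $m$. By the work of Brada\v{c} \cite{Bradac}, the Ramsey number itself has exponent $m$. The known constructions are much smaller. For $m=2$ in the symplectic space $\w(2r-1,2)$, Golovnev and Haviv \cite{GH} obtained the exponent $1.088$, and this was raised to $1.12895$ in \cite{BBIR}. The recent graphs of Lu, Wu and Zhou \cite{LWZ} yield the exponent $4/3$.

In this paper we decide, for every $m$, whether the Ramsey bound has the right exponent over $\F_2$. Put
\[
\gamma_m=m-\frac12\left\lfloor\frac{m-1}{2}\right\rfloor .
\]
Thus $\gamma_2=2$, $\gamma_3=5/2$, $\gamma_4=7/2$ and $\gamma_5=4$. In general $\gamma_m\le(3m+2)/4$, and $\gamma_m<m$ for all $m\ge3$.

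\begin{Theorem}\label{thm:main}
Let $\cP$ be a finite classical polar space of rank $r$ over $\F_2$.
\begin{enumerate}[(a)]
\item There is an absolute constant $C$ such that, for $r$ sufficiently large, $\cP$ has an explicit partial $2$-ovoid of size at least
\[
r^2\exp\bigl(-C\sqrt{\log r\,\log\log r}\,\bigr).
\]
Hence the largest partial $2$-ovoid of $\cP$ has size $r^{2-o(1)}$.
\item Every partial $m$-ovoid of $\cP$ has size less than $(2m+2)(2r+3)^{\gamma_m}$.
\end{enumerate}
\end{Theorem}

Both parts come from statements about graphs. We say that a square matrix $M$ over a field, indexed by the vertices of a graph $G$, \emph{represents} $G$ if its diagonal entries are nonzero and, for $u\neq v$, the entry $M_{uv}$ is nonzero exactly when $u$ and $v$ are adjacent. The basic example is $A_G+I$, where $A_G$ is the adjacency matrix. In Section~\ref{sec:upper} we prove the following.

\begin{Theorem}\label{thm:upper}
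Let $m\geq1$. If a $K_{m+1}$-free graph is represented over some field by a matrix of rank at most $t$, then it has fewer than $(2m+2)\,t^{\gamma_m}$ vertices.
\end{Theorem}

\begin{Corollary}\label{cor:upper}
Let $\cP$ be a finite classical polar space defined on an $n$-dimensional vector space over the field of order $p^h$, where $p$ is prime. Then every partial $m$-ovoid $\cO$ of $\cP$ satisfies
\[
|\cO|<(2m+2)\left(\binom{n+p-2}{p-1}^{h}+1\right)^{\gamma_m}.
\]
\end{Corollary}

Combining the Ramsey bound with the $p$-rank bounds on partial ovoids, as in \cite{BBIR}, gives the exponent $m$ in place of $\gamma_m$. So for a fixed field and fixed $m\ge3$ we gain a power of the rank in every family of polar spaces.

Theorem~\ref{thm:upper} also applies to nearly orthogonal sets. A subset of $\F^t$ is \emph{$m$-nearly orthogonal} if none of its vectors is self-orthogonal for the standard dot product and any $m+1$ of them contain an orthogonal pair. Its Gram matrix represents a $K_{m+1}$-free graph, so it has $O(t^{\gamma_m})$ elements. Over finite fields we know of no earlier upper bound beyond the Ramsey bound; see \cite{HMMW}. Over the reals, where Gram matrices are positive semidefinite, stronger bounds are known \cite{BallaLS,Rosenfeld}.

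In Section~\ref{sec:constructions} we turn to $m=2$, and construct the graphs behind Theorem~\ref{thm:main}(a).

\begin{Theorem}\label{thm:graphs}
There is an absolute constant $C$ such that, for every sufficiently large $t$, there is an explicit triangle-free graph $G$ with at least
\[
t^2\exp\bigl(-C\sqrt{\log t\,\log\log t}\,\bigr)
\]
vertices and with $\rk_{\F}(A_G+I)\le t$ for every field $\F$.
\end{Theorem}

The vertices of $G$ are integer vectors, and adjacency can be decided in time polynomial in $\log t$. The theorem has three further consequences. The exponent is best possible in each of them.

\begin{Corollary}\label{cor:lower}
\leavevmode
\begin{enumerate}[(a)]
\item Over any field of positive characteristic, the largest $2$-nearly orthogonal set in $\F^t$ has size $t^{2-o(1)}$.
\item Over any field, the minimum of $\rk(A_G+I)$ over all triangle-free graphs $G$ on $N$ vertices is $N^{1/2+o(1)}$.
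\item There are explicit graphs showing that $R(3,t)\ge t^{2-o(1)}$.
\end{enumerate}
\end{Corollary}

Part (a) answers, up to the $o(1)$ term, a question that goes back to Codenotti, Pudl\'ak and Resta \cite{CPR}. Over the reals the maximum is $2t$ \cite{Rosenfeld}. Part (b), over the reals, is the rank-Ramsey problem for triangles of Beniamini, Linial and Shraibman \cite{BLS}. Their upper bound $(3/8+o(1))N$ was improved to $(1/4+o(1))N$ in \cite{BBIR} and to $O(N^{3/4})$ in \cite{LWZ}.

As for part (c), the best constructive bound known to us is Alon's $R(3,t)=\Omega(t^{3/2})$ from 1994 \cite{Alon}. Our graphs also improve the recent constructive bounds $R(4,t)=\Omega(t^{5/3})$ of Han, Ihringer and Van Maldeghem \cite{HIV} and $R(5,t)=\Omega(t^{7/4})$ of Kandasamy, Zhou and Segal \cite{KZS}. See \cite{Verbeken} for larger cliques.

Several ideas in the proofs have earlier sources. Cancellation between low-rank matrices, leaving a diagonal matrix plus the adjacency matrix of a triangle-free graph, appears in \cite{CPR} and is developed in \cite{LWZ}. Those constructions use points and lines of a plane. We exclude triangles instead by Behrend's convexity argument \cite{Behrend}, in the manner of Ruzsa and Szemer\'edi \cite{RS}. Placing a bipartite graph on each block of a set system is a familiar step in Ramsey constructions; see for example \cite{MV}. Our upper bound is similar in spirit to the bound of Bruen and Ott \cite{BO} on the $p$-rank of a partial linear space in terms of its flags.

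\section{Background on polar spaces and ranks}\label{sec:background}

Let $q=p^h$ with $p$ prime. A finite classical polar space $\cP$ is given by a non-degenerate alternating, Hermitian or quadratic form on $\F_q^n$. Its points are the totally isotropic (or singular) subspaces of dimension $1$, and its generators are the maximal such subspaces. The common vector space dimension $r$ of the generators is the \emph{rank}, and $n\le 2r+2$. We refer to \cite{BvM} for these facts and for those in the next paragraph.

Write $f$ for the defining sesquilinear form, or for the associated bilinear form in the case of a quadric. Two distinct points $\langle x\rangle$ and $\langle y\rangle$ are adjacent in the \emph{collinearity graph} if $f(x,y)=0$. A set of points lies in a generator if and only if it is a clique. So the partial $m$-ovoids are exactly the sets of points that induce a $K_{m+1}$-free subgraph. The polar spaces of rank $r$ over $\F_2$ are $\w(2r-1,2)$, $\q(2r,2)$, $\q^+(2r-1,2)$ and $\q^-(2r+1,2)$. The first two are isomorphic, and the last two have parabolic hyperplane sections. Hence the collinearity graph of each of them contains that of $\w(2r-3,2)$ as an induced subgraph.

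\subsection{Some rank bounds}

We write $M\circ M'$ for the entrywise product of two matrices, and $J$ for the all-ones matrix. We use the standard inequalities
\[
\rk(M+M')\le\rk M+\rk M',\qquad \rk(M\circ M')\le\rk M\cdot\rk M'.
\]
If $M$ represents $G$, then an independent set of $G$ indexes an invertible diagonal submatrix of $M$. So the independence number satisfies
\begin{equation}\label{eq:alpha}
\alpha(G)\le\rk M .
\end{equation}
The next bound is well known (cf.\ \cite{BM}); we include the short proof.

\begin{Lemma}\label{lem:prank}
The collinearity graph $\Gamma$ of $\cP$ satisfies $\rk_{\F_q}(A_\Gamma+I)\le\binom{n+p-2}{p-1}^h+1$.
\end{Lemma}

\begin{proof}
Choose a spanning vector for each point. The entries of $A_\Gamma+I$ are
\[
1-f(x,y)^{q-1}=1-\prod_{i=0}^{h-1}\bigl(f(x,y)^{p-1}\bigr)^{p^i}.
\]
For fixed $y$, the function $f(x,y)^{p-1}$ is a homogeneous polynomial of degree $p-1$ in $x$. So the matrix with these entries has rank at most $\binom{n+p-2}{p-1}$. Applying a field automorphism to all entries preserves the rank, and the claim follows from the two inequalities above.
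\end{proof}

We will also use the following theorem of Lempel \cite{Lempel}.

\begin{Lemma}\label{lem:lempel}
A symmetric matrix over $\F_2$ of rank at most $t$ whose diagonal is not zero is the Gram matrix of a family of vectors in $\F_2^t$, with respect to the standard dot product.
\end{Lemma}

\section{A rank bound on partial \texorpdfstring{$m$}{m}-ovoids}\label{sec:upper}

The Ramsey bound uses the rank only through \eqref{eq:alpha}. We use it a second time, on a matrix indexed by cliques, to show that a $K_{2s}$-free graph has few cliques of size $s$. Throughout this section $G$ is a graph on $N$ vertices that is represented by a matrix $M$ of rank at most $t$. We write $a_i$ for the number of its cliques of size $i$, with $a_0=1$.

\begin{Lemma}\label{lem:few}
If $G$ is $K_{2s}$-free, then $\displaystyle a_s\le\sum_{j=1}^{s}a_{s-j}\,t^{j^2}$.
\end{Lemma}

\begin{proof}
For sets of vertices $S$ and $T$, put
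\[
\Pi(S,T)=\prod_{u\in S}\prod_{v\in T}M_{uv}.
\]
If $S$ and $T$ are cliques, then $\Pi(S,T)\neq0$ if and only if $S\cup T$ is a clique. For each clique $R$ with $0\le|R|<s$, define a matrix $Y_R$, indexed by the cliques of size $s$, by
\[
Y_R(S,T)=\begin{cases}\Pi(S,T)&\text{if }R\subseteq S\cap T,\\0&\text{otherwise.}\end{cases}
\]

Let $j=s-|R|$. We claim that $\rk Y_R\le t^{j^2}$. Only the rows and columns that contain $R$ matter, and for these
\[
\Pi(S,T)=\Pi(S,R)\cdot\Pi(R,T\setminus R)\cdot\Pi(S\setminus R,T\setminus R).
\]
The first two factors only rescale rows and columns. Fix an order on the vertices. The third factor is then the entrywise product of $j^2$ matrices, where the one with index $(k,l)$ records the entry of $M$ at the $k$-th vertex of $S\setminus R$ and the $l$-th vertex of $T\setminus R$. Each of these matrices is obtained by selecting rows and columns of $M$, with repetitions, so it has rank at most $t$. This proves the claim.

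Now let $Y=\sum_R(-1)^{|R|}Y_R$, so that
\[
Y(S,T)=\Pi(S,T)\sum_{R\subseteq S\cap T,\ |R|<s}(-1)^{|R|}.
\]
If $S\cap T=\emptyset$, then $\Pi(S,T)=0$ because $G$ has no clique of size $2s$. If $0<|S\cap T|<s$, then the alternating sum is $0$. If $S=T$, then the alternating sum is $(-1)^{s+1}$ and $\Pi(S,S)\ne0$. So $Y$ is an invertible diagonal matrix, and $a_s=\rk Y\le\sum_R\rk Y_R$.
\end{proof}

In the other direction, a small independence number forces many cliques.

\begin{Lemma}\label{lem:many}
If $t\ge2$ and $N\ge4t^{s-1}$, then for $1\le i\le s$ we have $a_i>0$ and
\[
\frac{i\,a_i}{a_{i-1}}\ge\frac{N}{t^{i-1}}-2\ge\frac{N}{2t^{i-1}}.
\]
\end{Lemma}

\begin{proof}
The second inequality follows from $N\geq4t^{s-1}$. We prove the first by induction on $i$, the case $i=1$ being clear. Let $\kappa_i=i!\,a_i$ be the number of ordered cliques of size $i$, so that the ratio in question is $\kappa_i/\kappa_{i-1}$.

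Suppose that the statement holds for some $i<s$. For an ordered clique $R$ of size $i-1$, let $d_R$ be the number of its common neighbours. Then $\sum_Rd_R=\kappa_i$. By \eqref{eq:alpha} and Tur\'an's theorem, the common neighbours of $R$ contain at least $d_R(d_R/t-1)$ ordered pairs of adjacent vertices. By the Cauchy--Schwarz inequality,
\[
\kappa_{i+1}\ge\sum_R\left(\frac{d_R^2}{t}-d_R\right)\ge\frac{\kappa_i^2}{t\,\kappa_{i-1}}-\kappa_i .
\]
Hence $\kappa_{i+1}/\kappa_i\ge(N/t^{i-1}-2)/t-1\ge N/t^i-2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
If $t=1$, then $G$ is complete by \eqref{eq:alpha}, and $N\le m$. So let $t\ge2$.

First let $m=2s-1$. Then $\gamma_m=(3s-1)/2$ and $2m+2=4s$. Suppose that $N\ge4s\,t^{(3s-1)/2}$. For $1\le j\le s$, Lemma~\ref{lem:many} gives
\[
\frac{a_{s-j}}{a_s}\le\prod_{i=s-j+1}^{s}\frac{2s\,t^{i-1}}{N}
=\left(\frac{2s}{N}\right)^{j}t^{j(2s-j-1)/2}
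\le2^{-j}\,t^{-j(s+j)/2}\le2^{-j}\,t^{-j^2}.
\]
Dividing the inequality of Lemma~\ref{lem:few} by $a_s$, we find $1\le\sum_{j=1}^s2^{-j}$, a contradiction.

Now let $m=2s$, so that $\gamma_m=(3s+1)/2$. The neighbourhood of a vertex is $K_{2s}$-free and is represented by a submatrix of $M$. By the first case, all degrees are less than $4s\,t^{(3s-1)/2}$. A maximal independent set has at most $t$ vertices, and every other vertex has a neighbour in it. Hence
\[
N<t\bigl(4s\,t^{(3s-1)/2}+1\bigr)\le(2m+1)\,t^{\gamma_m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:upper} and Theorem \ref{thm:main}(b)]
Apply Theorem~\ref{thm:upper} to the subgraph of the collinearity graph induced on $\cO$, with the rank bound of Lemma~\ref{lem:prank}. Over $\F_2$ this rank bound is $n+1\le2r+3$.
\end{proof}

\section{Constructions}\label{sec:constructions}

We first outline the idea. Up to a matrix of low rank, the identity matrix on a set of words is a sum of bipartite adjacency matrices, each of which joins only words that share a prefix. This sum has large rank because there are many prefixes. We therefore replace the test ``same prefix'' by the weaker test ``same label'', where the number of labels is only about the square root of the number of words. The rank then becomes small, and the pairs that pass the new test but not the old one form the edges of our graph. The labels are chosen so that these pairs contain no triangle.

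\subsection{Triangle-free graphs from labels}

Fix integers $d\ge2$ and $\ell\ge1$, and put
\[
b=2^\ell,\qquad L=\ell\binom d2,\qquad Z=\{0,\dots,b-1\}^d .
\]
We regard the entries of $z\in Z$ as numbers with $\ell$ binary digits. List the $L$ triples $(i,j,\sigma)$ with $1\le i<j\le d$ and $1\le\sigma\le\ell$ in lexicographic order. We call $c\in\{1,\dots,L\}$ a \emph{colour}, and write $(i(c),j(c),\sigma(c))$ for the $c$-th triple. Note that $i(c)$ is non-decreasing in $c$.

For each colour $c$ we define two symmetric functions $P_c,B_c\colon Z\times Z\to\{0,1\}$. With $(i,j,\sigma)$ the triple of $c$:
\begin{itemize}
\item $P_c(z,z')=1$ if and only if $z_k=z_k'$ for all $k<i$;
\item $B_c(z,z')=1$ if and only if $z_i\ne z_i'$, the first binary digit in which $z_i$ and $z_i'$ differ is the $\sigma$-th, and $z_j\ne z'_j$.
\end{itemize}
The graph on $Z$ defined by $B_c$ is bipartite, since each of its edges changes the $\sigma$-th digit of the $i$-th entry.

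Next we define the labels. For $1\le k\le d$, let $\mu_k(c)=c$ if $k<i(c)$, and let $\mu_k(c)=0$ otherwise. For colours $c<c'$ we have
\begin{equation}\label{eq:mono}
\mu_k(c')\ge\mu_k(c)\ \text{ for all }k,\qquad \mu_k(c')>\mu_k(c)\ \text{ for }k<i(c').
\end{equation}
Put
\[
\varphi_c(z)=\Bigl(\mu_1(c)z_1,\ \dots,\ \mu_d(c)z_d,\ \sum_{k=1}^d\mu_k(c)z_k^2\Bigr)\in\mathbb Z^{d+1}.
\]
This vector depends only on the entries $z_k$ with $k<i(c)$, and it lies in the box
\[
X=\{0,\dots,Lb-1\}^d\times\{0,\dots,Ldb^2-1\}.
\]
The \emph{label} of $u=(x,z)\in X\times Z$ in colour $c$ is
\[
\lambda_c(u)=x+\varphi_c(z)\in\mathbb Z^{d+1}.
\]
For each $c$ there are at most $|X+X|\le2^{d+1}|X|$ labels.

\begin{Definition}\label{def:graph}
The graph $G(d,\ell)$ has vertex set $X\times Z$. Two vertices $u=(x,z)$ and $u'=(x',z')$ are \emph{joined in colour $c$} if
\[
\lambda_c(u)=\lambda_c(u'),\qquad P_c(z,z')=0,\qquad B_c(z,z')=1.
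\]
They are adjacent if they are joined in some colour.
\end{Definition}

\begin{Lemma}\label{lem:two}
If $u$ and $u'$ are joined in colour $c$, then $\lambda_{c'}(u)\neq\lambda_{c'}(u')$ for every colour $c'\ne c$. In particular, every edge has exactly one colour.
\end{Lemma}

\begin{proof}
Suppose that $u=(x,z)$ and $u'=(x',z')$ have equal labels in both colours. Subtracting the two equations gives
\[
\bigl(\mu_k(c')-\mu_k(c)\bigr)(z_k-z'_k)=0\qquad(1\le k\le d).
\]
By \eqref{eq:mono}, the first factor is nonzero for all $k<\max\{i(c),i(c')\}$. Hence $P_c(z,z')=1$, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:trianglefree}
The graph $G(d,\ell)$ is triangle-free.
\end{Proposition}

\begin{proof}
Suppose that $u=(x,z)$, $u'=(x',z')$ and $u''=(x'',z'')$ form a triangle. Its edges do not all have the same colour $c$, because $B_c$ defines a bipartite graph. If exactly two edges have colour $c$, then all three vertices have the same label in colour $c$. This contradicts Lemma~\ref{lem:two} for the third edge.

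So we may assume that the edges $uu'$, $u'u''$ and $u''u$ have colours $c_1<c_2<c_3$, respectively. Add the three equations
\[
\lambda_{c_1}(u)=\lambda_{c_1}(u'),\qquad\lambda_{c_2}(u')=\lambda_{c_2}(u''),\qquad\lambda_{c_3}(u'')=\lambda_{c_3}(u).
\]
The vectors $x,x',x''$ cancel, and we are left with
\[
(\varphi_{c_2}-\varphi_{c_1})(z')+(\varphi_{c_3}-\varphi_{c_2})(z'')=(\varphi_{c_3}-\varphi_{c_1})(z).
\]
Put $\xi_k=\mu_k(c_2)-\mu_k(c_1)$ and $\eta_k=\mu_k(c_3)-\mu_k(c_2)$. The first $d$ coordinates of this equation, and its last coordinate, say that
\[
\xi_kz'_k+\eta_kz''_k=(\xi_k+\eta_k)z_k\quad(1\le k\le d),\qquad
\sum_{k}\bigl(\xi_k{z'_k}^2+\eta_k{z''_k}^2\bigr)=\sum_k(\xi_k+\eta_k)z_k^2 .
\]
Therefore
\[
\sum_k\bigl(\xi_k(z'_k-z_k)^2+\eta_k(z''_k-z_k)^2\bigr)
=2\sum_k(\xi_k+\eta_k)z_k^2-2\sum_kz_k(\xi_kz'_k+\eta_kz''_k)=0 .
\]
By \eqref{eq:mono}, all $\xi_k$ and $\eta_k$ are non-negative, and $\xi_k>0$ for $k<i(c_1)$. So $z_k'=z_k$ for all $k<i(c_1)$, that is, $P_{c_1}(z,z')=1$. This is impossible, since $uu'$ has colour $c_1$.
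\end{proof}

\subsection{The rank of the construction}

Let $\Delta(z,z')$ be the number of coordinates in which $z$ and $z'$ differ.

\begin{Lemma}\label{lem:identity}
For all $z,z'\in Z$,
\[
1-\Delta(z,z')+\sum_{c=1}^LP_c(z,z')B_c(z,z')=\begin{cases}1&\text{if }z=z',\\0&\text{otherwise.}\end{cases}
\]
\end{Lemma}

\begin{proof}
If $z=z'$, then every $B_c(z,z')$ is $0$. Let $z\ne z'$. Then $P_c(z,z')B_c(z,z')=1$ exactly when $i(c)$ is the first coordinate in which $z$ and $z'$ differ, $\sigma(c)$ is the first digit in which these two entries differ, and $j(c)$ is one of the other coordinates in which $z$ and $z'$ differ. There are $\Delta(z,z')-1$ such colours.
\end{proof}

\begin{Proposition}\label{prop:rank}
Let $A$ be the adjacency matrix of $G(d,\ell)$. Over every field,
\[
\rk(A+I)\le2^{d+2}Lb^2|X| .
\]
\end{Proposition}

\begin{proof}
We view $\Delta$, $P_c$ and $B_c$ as integer matrices indexed by $X\times Z$, with entries that depend only on the $Z$-components. Let $E_c$ be the $(0,1)$-matrix that records whether two vertices have the same label in colour $c$. Let $E_0$ record whether they have the same $X$-component. By Definition~\ref{def:graph} and Lemma~\ref{lem:two},
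\[
A=\sum_cE_c\circ(J-P_c)\circ B_c .
\]
If $P_c(z,z')=1$, then $\varphi_c(z)=\varphi_c(z')$. Hence $E_c\circ P_c=E_0\circ P_c$, and Lemma~\ref{lem:identity} gives
\[
I=E_0\circ(J-\Delta)+\sum_cE_c\circ P_c\circ B_c .
\]
Adding these two equations, we obtain the following identity over $\mathbb Z$:
\begin{equation}\label{eq:key}
A+I=E_0\circ(J-\Delta)+\sum_{c=1}^LE_c\circ B_c .
\end{equation}

We bound the ranks on the right by counting distinct rows, which works over every field. The row of $E_c\circ B_c$ at $u=(x,z)$ is determined by $\lambda_c(u)$, $z_{i(c)}$ and $z_{j(c)}$. So this matrix has rank at most $2^{d+1}b^2|X|$. The matrix $E_0$ has $|X|$ distinct rows. The matrix $E_0\circ\Delta$ is a sum of $d$ matrices, one for each coordinate $k$, whose rows are determined by $x$ and $z_k$. Altogether
\[
\rk(A+I)\le\bigl(1+db+2^{d+1}Lb^2\bigr)|X|\le2^{d+2}Lb^2|X| .\qedhere
\]
\end{proof}

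\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Take $\ell=\lceil d\log_2d\rceil$, so that $\log b=d\log d+O(1)$ and $\log L=O(\log d)$. Since $|X|=(Lb)^dLdb^2$, we have $\log|X|=d^2\log d+O(d\log d)$. Let $N_d=b^d|X|$ be the number of vertices of $G(d,\ell)$, and let $T_d=2^{d+2}Lb^2|X|$ be the bound of Proposition~\ref{prop:rank}. Then
\[
\log T_d=d^2\log d+O(d\log d),\qquad\log N_d=2d^2\log d+O(d\log d).
\]
Given a large $t$, choose the largest $d$ with $T_d\le t$. As $t<T_{d+1}$, we get $\log t=d^2\log d+O(d\log d)$. It follows that $d\log d=O(\sqrt{\log t\log\log t})$ and
\[
\log N_d=2\log t-O\bigl(\sqrt{\log t\log\log t}\,\bigr).
\]
By Propositions~\ref{prop:trianglefree} and~\ref{prop:rank}, the graph $G(d,\ell)$ has the required properties. Both $L$ and the bit length of a vertex are polynomial in $d$, so Definition~\ref{def:graph} decides adjacency in time polynomial in $\log t$.
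\end{proof}

\subsection{Partial \texorpdfstring{$2$}{2}-ovoids, nearly orthogonal sets and Ramsey graphs}

It remains to turn graphs into sets of vectors, as in \cite{BBIR,GH}. In each case the vectors can be computed from the adjacency matrix by Gaussian elimination.

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $G$ be the graph of Theorem~\ref{thm:graphs} for $t=2r-3$, and let $N$ be its number of vertices. Over $\F_2$ the matrix $J-(A_G+I)$ is symmetric with zero diagonal, and has rank at most $2r-2$. It defines an alternating form on $\F_2^N$, and the quotient by the radical embeds in the symplectic space of dimension $2r-2$. Let $y_u$ be the image of the basis vector that belongs to the vertex $u$. For $u\ne v$, the vectors $y_u$ and $y_v$ are orthogonal if and only if $u$ and $v$ are adjacent.

Vertices with the same image are adjacent, so at most two vertices share an image. The nonzero vectors $y_u$ therefore give at least $N/2-1$ points of $\w(2r-3,2)$. No three of these points are pairwise collinear, as $G$ is triangle-free. By Section~\ref{sec:background}, they yield a partial $2$-ovoid of $\cP$, which has the stated size after adjusting $C$. The matching upper bound $O(r^2/\log r)$ is the Ramsey bound of \cite{BBIR}.
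\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lower}]
By \eqref{eq:alpha} and the bound $R(3,t)=O(t^2/\log t)$ of \cite{AKS}, a triangle-free graph represented by a matrix of rank at most $t$ has $O(t^2/\log t)$ vertices. This gives the upper bound in (a) and the lower bound in (b).

For the lower bound in (a) we may assume that $\F=\F_p$. Let $G$ be the graph of Theorem~\ref{thm:graphs} with rank at most $\lfloor t/2\rfloor$. We claim that $A_G+I$ is the Gram matrix of a family of vectors in $\F_p^t$. For $p=2$ this follows from Lemma~\ref{lem:lempel}. For odd $p$, diagonalise the symmetric matrix $A_G+I$ by congruence, and write each of the at most $\lfloor t/2\rfloor$ nonzero diagonal entries as a sum of two squares. None of the resulting vectors is self-orthogonal, and any three of them contain an orthogonal pair. As before, at most two vertices share a vector.

For the upper bound in (b), apply Theorem~\ref{thm:graphs} with
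\[
t=\Bigl\lceil\sqrt N\exp\bigl(C\sqrt{\log N\log\log N}\,\bigr)\Bigr\rceil .
\]
For large $N$ the graph has at least $N$ vertices, and we take an induced subgraph on $N$ of them. Part (c) follows from Theorem~\ref{thm:graphs} and \eqref{eq:alpha}.
\end{proof}

\section{Conclusion}

In binary polar spaces, the Ramsey bound on partial $m$-ovoids has the correct exponent exactly when $m\le2$. We have not determined the correct exponent for $m\ge3$. For $m=3$ our results place the maximum size between $r^{2-o(1)}$ and $O(r^{5/2})$. For large $m$, the exponent lies between $\Omega(m/\log m)$, by the work of Chawin and Haviv \cite{CH}, and $(3m+2)/4$. It would be interesting to know whether it grows linearly in $m$.

For $m=2$, a factor $\exp(O(\sqrt{\log r\log\log r}))$ remains between the two bounds. It comes from the convexity argument, and we do not know whether a loss of Behrend type is necessary. One may also ask whether, over each fixed larger field, the largest partial $2$-ovoid has size $k^{2-o(1)}$, where $k$ is the largest size of a partial ovoid.

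\end{document}
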